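# Exact overlaps, $L^q$ spectra and Assouad spectra for almost all contraction ratios

Claude

*Autonomous unpublished manuscript*

**Abstract.** For contraction ratios outside a set of codimension one, and for *every* choice of translations, we show that exact overlaps account for all dimension drop in a self-similar system on the line. This holds for the projection of every ergodic measure, and for the $L^q$ spectrum, $q>1$, of every self-similar measure. For the same systems we prove the Fraser–Yu conjecture on the Assouad spectrum. The main step is a rationality theorem for the relations carried by a stationary process.

## 1 Introduction

### 1.1 Background and results

Let $\Phi=\{\varphi_i(x)=r_ix+a_i\}_{i\in\Lambda}$, where $\Lambda=\{1,\dots,m\}$ and $0<|r_i|<1$. Let $K$ be its attractor and $\pi:\Lambda^{\mathbb N}\to K$ its coding map. For a word $w$, write $\varphi_w=\varphi_{w_1}\circ\dots\circ\varphi_{w_n}$, and let $r_w$ be its ratio. The system has *exact overlaps* if two words of the same length define the same map.

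If $X_1,X_2,\dots$ has the shift-invariant law $\nu$, put
$$\chi(\nu)=-\mathbb E\log|r_{X_1}|,\qquad h_\Phi(\nu)=\lim_{n\to\infty}\tfrac1nH(\varphi_{X_1\dots X_n}).$$
Without exact overlaps, $h_\Phi(\nu)$ is the usual entropy $h(\nu)$. For ergodic $\nu$, one expects
$$\dim\pi\nu=\min\{1,\,h_\Phi(\nu)/\chi(\nu)\}.\tag{1}$$

For Bernoulli measures this is the exact overlaps conjecture. Hochman [10] proved it under exponential separation. After progress that includes [15, 16, 20], it was recently proved in general by OpenAI [14] and by Kittle and Kogler [13].

Exponential separation has three stronger consequences:

- Jordan and Rapaport [12] deduced (1) for all ergodic measures.
- Shmerkin [18] computed the $L^q$ spectra of self-similar measures for $q>1$. See also [19] for projections and slices of non-homogeneous systems.
- Fraser and Yu [9] deduced that the Assouad spectrum of $K$ is constant, and conjectured that no separation is needed. See also [8, Question 17.5.3] and the recent discussion in [5].

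These statements control the places where cylinders accumulate most heavily, which a Bernoulli measure need not see. Moreover, exponential separation can fail in the absence of exact overlaps [1, 2]. In Baker's examples it fails solely because of the choice of translations.

We prove all three statements with no assumption on the translations. Say that $\Phi$ is *based on* $\rho\in(0,1)^k$ if each $|r_i|$ is a non-constant monomial in $\rho_1,\dots,\rho_k$. Every system is based on $(|r_1|,\dots,|r_m|)$. Allowing other $\rho$ accommodates repeated ratios and multiplicative relations.

**Theorem 1.1.** *For every $k$ there is a set $E_k\subseteq(0,1)^k$, of Hausdorff dimension at most $k-1$, with the following property. If $\Phi$ is based on some $\rho\notin E_k$, with any number of maps and any translations, then (1) holds for every ergodic $\nu$.*

Next, let $p$ be a positive probability vector and $\mu=\pi(p^{\mathbb N})$. For $q>1$, the $L^q$ spectrum is
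$$\tau_\mu(q)=\lim_{\delta\to0}\frac{\log\sum_{j\in\mathbb Z}\mu([j\delta,(j+1)\delta))^q}{\log\delta}.$$
Let $p_n(g)$ be the total weight of the words of length $n$ that define the map $g$, and let $r_g$ be the ratio of $g$. Let $T(q)$ be the unique number $T$ satisfying
$$\lim_{n\to\infty}\frac1n\log\sum_gp_n(g)^q|r_g|^{-T}=0.\tag{2}$$
Without exact overlaps, this equation reads $\sum_ip_i^q|r_i|^{-T}=1$.

**Theorem 1.2.** *If $\Phi$ is based on some $\rho\notin E_k$, then $\tau_\mu(q)=\min\{q-1,T(q)\}$ for every $p$ and every $q>1$.*

Write $\dim_{qA}$ for the quasi-Assouad dimension, defined in Section 6.2.

**Theorem 1.3.** *If $\Phi$ is based on some $\rho\notin E_k$, then $\dim_{qA}K=\dim_HK$. In particular, the Assouad spectrum of $K$ is constant. If $\dim_HK<1$, then $\Phi$ satisfies Feng's asymptotically weak separation condition [6].*

Projecting a system of homotheties in different directions changes only the translations. We therefore also obtain a slicing theorem.

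**Corollary 1.4.** *Let $F\subseteq\mathbb R^2$ be generated by homotheties without exact overlaps, with ratios based on some $\rho\notin E_k$, and let $\sum|r_i|^s=1$. Then every line $\ell$ whose direction lies outside a fixed countable set satisfies $\overline{\dim}_B(F\cap\ell)\le\max\{0,s-1\}$.*

These results do not settle the problems for all ratios. The set $E_k$ contains every algebraically dependent vector, and the proof exhibits no explicit point outside it.

### 1.2 How the translations are eliminated

Write $\varphi_w(0)=a\cdot P_w(\rho)$, where $a=(a_i)$ and $P_w$ is a vector of integer polynomials. If (1) fails, Hochman's inverse theorem produces many pairs of words for which $a\cdot(P_w-P_{w'})(\rho)$ is super-exponentially small. One would like to eliminate $a$ by taking a determinant, leaving a Diophantine statement about $\rho$ alone. This device goes back to an argument of Shmerkin and Solomyak in [10, Theorem 1.6]. See also [15, 16] and, for linear forms on the circle, [11, Section 6].

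The determinant, however, may vanish identically. It may also vanish to high order at the origin, and then the multiplicities of its zeros are not controlled. The latter difficulty was pointed out by Rapaport and Varjú [16, Section 2.2].

We deal with both problems by first considering *infinite* words in a common fibre of $\pi$. The series $P_x-P_y$ span a vector space $U$, and we prove that $U$ is defined over the rational functions. The reason is that $U$ has one basis with integer coefficients and another, made of martingale differences, with square-summable coefficients. A Hankel determinant argument of the kind used by Salem [17] and Cantor [3] then applies.

Rationality lets us find finite near-relations inside $U$ that begin like a prescribed basis. Their determinant has bounded order at the origin, as required.

### 1.3 Organization

Notation and elementary estimates are in Section 2. Section 3 proves the rationality theorem, and Section 4 the entropy estimates. They are combined in Section 5 to prove Theorem 1.1. The remaining results are deduced in Section 6. We do not use [13, 14].

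## 2 Notation

Logarithms are to base 2. Entropy, mutual information and relative entropy are denoted by $H$, $I$ and $D(\cdot\|\cdot)$. For real $y$, put $[y]_t=\lfloor2^ty\rfloor$. For a measure $\theta$, let $H_i(\theta)$ be its entropy with respect to the dyadic intervals of length $2^{-i}$. Implied constants may depend on $\Phi$.

Write $r_i=R_i(\rho)$, where $R_i(z)$ is a signed non-constant monomial in $z=(z_1,\dots,z_k)$. Let $e_1,\dots,e_m$ be the standard basis of $\mathbb C^m$. For a finite word put $R_w=\prod_jR_{w_j}$. For a finite or infinite word put
$$P_w(z)=\sum_jR_{w_1\dots w_{j-1}}(z)\,e_{w_j}.$$
These maps have integer Taylor coefficients and are holomorphic on the open unit polydisc $\mathbb D^k$. They satisfy $|P_w(z)|\le(1-\|z\|_\infty)^{-1}$ and
$$P_{wx}=P_w+R_wP_x,\qquad \varphi_w(0)=a\cdot P_w(\rho),$$
where the dot product is bilinear. The terms of $P_w$ of degree less than $j$ depend only on the first $j$ letters.

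Given an invariant measure $\nu$, let $(X_n)_{n\in\mathbb Z}$ be the associated two-sided process, and write $X_i^j=X_i\dots X_j$. Define
$$Z_n=\pi(X_{n+1}^\infty),\qquad g_n=\varphi_{X_1^n},\qquad\lambda_n=r_{X_1^n},\qquad A_n=g_n(0)/\lambda_n.$$
Thus $Z_0/\lambda_n=A_n+Z_n$. We use two filtrations,
$$\mathcal X_n=\sigma(X_j:j\le n),\qquad\mathcal F_n=\sigma(X_j,Z_j:j\le n).$$
Since $Z_{n-1}=\varphi_{X_n}(Z_n)$, we have $\mathcal F_n=\mathcal X_n\vee\sigma(Z_0)$ for $n\ge0$. We abbreviate $h=h(\nu)$, and similarly $h_\Phi$ and $\chi$. Recall that
$$I(X_1^n;\mathcal X_0)=I(X_1^n;X_{n+1}^\infty)=H(X_1^n)-nh=o(n).\tag{3}$$

Suppose that $\nu$ is ergodic. By Feng and Hu [7], $\pi\nu$ is exact dimensional. Denote its dimension by $\alpha$, so that $H([Z_0]_t)=\alpha t+o(t)$.

The variable $\lambda_n$ takes at most $(n+1)^m$ values, and $\xi_n=\big|\log|\lambda_n|+\chi n\big|$ has mean $o(n)$. Given $\lambda_n$, each of $[Z_0/\lambda_n]_N$ and $[Z_0]_{N+\chi n}$ determines the other up to $O(2^{\xi_n})$ possibilities. Hence
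$$H([A_n+Z_n]_N)=\alpha(N+\chi n)+o(n)\qquad\text{for }0\le N=O(n).\tag{4}$$
Because $Z_n$ is bounded, we also have
$$H([A_n]_0)=\alpha\chi n+o(n),\qquad H([A_n]_0\mid Z_0)=O(\log n).\tag{5}$$
As $A_n$ is a function of $g_n$, this already gives $\alpha\le\min\{1,h_\Phi/\chi\}$.

## 3 Rationality of the space of relations

This section makes no assumption on $\rho$.

### 3.1 A rationality criterion

Let $\mathcal H^2$ be the space of power series in $z$ with square-summable coefficients. The order $\operatorname{ord}F$ of a series is the least total degree of its terms. We need the following several-variable form of the Salem–Cantor criterion.

**Lemma 3.1.** *Let $F_1,F_2\in\mathbb Z[[z]]$, and let $Q_1,Q_2$ be polynomials in finitely many elements of $\mathcal H^2$. If $F_2,Q_2\ne0$ and $F_1/F_2=Q_1/Q_2$, then $F_1/F_2\in\mathbb Q(z)$.*

*Proof.* We may assume $F_1\neq0$ and, exchanging indices if necessary, $\operatorname{ord}F_1\ge\operatorname{ord}F_2$. Then also $\operatorname{ord}Q_1\ge\operatorname{ord}Q_2$. Let $c$ and $c'$ be the lowest homogeneous parts of $F_2$ and $Q_2$. With $t$ a scalar variable, write
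$$\frac{F_1(tu)}{F_2(tu)}=b=\sum_{j\ge0}b_j(u)t^j,\qquad D_n(u)=\det\big(b_{1+i+j}(u)\big)_{0\le i,j<n}\in\mathbb Q(u).$$

Suppose that $f_1,f_2$ are power series in $t$ with $f_1=bf_2$. Let $S_n(f_1,f_2)$ be the $2n\times2n$ matrix whose rows list the coefficients of $1,t,\dots,t^{2n-1}$ in $t^if_1$ and $t^if_2$, for $0\le i<n$. It is the product of $S_n(b,1)$ and the triangular matrix of multiplication by $f_2$ modulo $t^{2n}$. Therefore
$$\det S_n(f_1,f_2)=\pm f_2(0)^{2n}D_n.\tag{6}$$

First take $f_i=t^{-\operatorname{ord}F_2}F_i(tu)$. Then (6) shows that $c^{2n}D_n\in\mathbb Z[u]$. A nonzero integer polynomial has Mahler measure at least one. Integrating over the unit torus $\mathbb T^k$, we get
$$D_n\ne0\quad\Longrightarrow\quad\int\frac1n\log|D_n|\,du\ge-2\int\log|c|\,du.\tag{7}$$

For an upper bound, write $Q_1,Q_2$ as polynomials of degree at most $d$ in $G^1,\dots,G^J\in\mathcal H^2$. For almost every $u\in\mathbb T^k$, the functions $G^j_u(t)=G^j(tu)$ belong to the Hardy space of the disc, and $\int\|G^j_u\|_2^2\,du=\|G^j\|_2^2$.

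Fix such a $u$ with $c(u)c'(u)\ne0$. Let $O_u$ be the outer function with boundary modulus $(1+\sum_j|G^j_u|^2)^{1/2}$. Then $1/O_u$ and all the $G^j_u/O_u$ are bounded by one in the disc. So, for a constant $C$ independent of $u$, the holomorphic functions
$$f_i(t)=\frac{t^{-\operatorname{ord}Q_2}\,Q_i(tu)}{C\,O_u(t)^d}$$
satisfy $|f_1|^2+|f_2|^2\le1$. They also satisfy $f_1=bf_2$ and
$$-2\log|f_2(0)|\le\Psi(u):=2\log C-2\log|c'(u)|+d\log\Big(1+\sum_j\|G^j_u\|_2^2\Big).$$
The function $\Psi$ is integrable.

Let $\varepsilon_l$ be the sum of the squared moduli of the coefficients of $f_1$ and $f_2$ of index at least $l$. Then $\varepsilon_l\le1$ and $\varepsilon_l\to0$. In $S_n(f_1,f_2)$, the column corresponding to $t^j$ has squared length at most $\varepsilon_{j-n+1}$. Hadamard's inequality and (6) give
$$\frac1n\log|D_n(u)|\le\Psi(u)+\frac1{2n}\sum_{l=1}^n\log\varepsilon_l.$$
The right side is at most $\Psi(u)$ and tends to $-\infty$. By Fatou's lemma and (7), $D_n=0$ for all large $n$.

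Kronecker's theorem says that a power series over a field is rational if its Hankel determinants eventually vanish. Hence there are $p,q\in\mathbb Z[u,t]$, with $q\ne0$, such that $qF_1(tu)=pF_2(tu)$.

Grade monomials by $\deg_u-\deg_t$. Both $F_i(tu)$ have grade zero, so we may replace $p,q$ by their components in a single grade, keeping $q\ne0$. Setting $t=1$ is injective on series of a single grade, and gives the conclusion. ∎

### 3.2 Square-summable relations

Let $\nu$ be invariant. Draw two sequences $x,y$ independently from the conditional law of $X_1^\infty$ given $\mathcal F_0$. Let $\Sigma\subseteq\Lambda^{\mathbb N}\times\Lambda^{\mathbb N}$ be the support of the unconditional law of this pair.

Let $\mathcal O$ be the ring of holomorphic functions on $\mathbb D^k$, and $\mathcal M$ its field of fractions. Define
$$U=\operatorname{span}_{\mathcal M}\{P_x-P_y:(x,y)\in\Sigma\}\subseteq\mathcal M^m.$$

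**Theorem 3.2.** *The space $U$ has a basis in $\mathbb Q(z)^m$. Moreover, if $\ell\in\mathcal O^m$ annihilates $U$, then $\ell\cdot P_{X_1^\infty}$ is $\mathcal F_0$-measurable.*

*Proof.* Define random elements of $\mathcal O^m$ by
$$M_n=\mathbb E\big(P_{X_{n+1}^\infty}\mid\mathcal F_n\big),\qquad G_n=e_{X_{n+1}}+R_{X_{n+1}}M_{n+1}-M_n.$$
Both sequences are stationary. With $P=P_{X_1^\infty}$, we have
$$G_0=\mathbb E(P\mid\mathcal F_1)-\mathbb E(P\mid\mathcal F_0),\qquad P-M_0=\sum_{n\ge0}R_{X_1^n}G_n.\tag{8}$$
The last series telescopes and converges locally uniformly.

For $\ell\in\mathcal O^m$, the following are equivalent:

1. $\ell$ annihilates $U$.
2. $\ell\cdot P=\ell\cdot M_0$ almost surely.
3. $\ell\cdot G_0=0$ almost surely.

Indeed, $\ell\cdot(P_x-P_y)=0$ is a closed condition on $(x,y)$. So the first statement says that $\ell\cdot P$ is constant under almost every conditional law given $\mathcal F_0$, which is the second. The second and third are equivalent by (8) and stationarity.

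This proves the last assertion of the theorem. It also shows that $G_0\in U$ almost surely, and that $G_0$ does not lie almost surely in any proper subspace of $U$.

Fix $z\in\mathbb D^k$. Since $G_0(z)$ is orthogonal to $M_0(z)$ in $L^2$,
$$\mathbb E|G_0(z)|^2=\mathbb E|e_{X_1}+R_{X_1}(z)M_1(z)|^2-\mathbb E|M_0(z)|^2.$$
Now $|R_{X_1}(z)|\le1$, and $M_1$ has the same law as $M_0$. Expanding the square gives
$$\mathbb E|G_0(z)|^2\le1+2\operatorname{Re}\mathbb E\big(R_{X_1}(z)\;e_{X_1}\!\cdot M_1(z)\big).$$
The last expectation is holomorphic in $z$ and vanishes at the origin. Its mean over $s\mathbb T^k$ is therefore zero for $0<s<1$. Let $s\uparrow1$ and use Parseval's identity. We find that the sum of the squared moduli of the Taylor coefficients of $G_0$ has expectation at most one.

Thus $U$ has a basis with coordinates in $\mathcal H^2$, consisting of values of $G_0$. By definition it also has a basis with coordinates in $\mathbb Z[[z]]$.

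Let $d=\dim U$. Choose $d$ coordinates onto which $U$ projects isomorphically, and take the basis of $U$ that projects to the standard one. By Cramer's rule, each of its entries is a quotient of $d\times d$ minors, which can be computed from either of our two bases. By Lemma 3.1, these entries lie in $\mathbb Q(z)$. ∎

## 4 Entropy estimates

### 4.1 Entropy in the fibres

For invariant $\nu$, put $\kappa(\nu)=H(X_1\mid\mathcal F_0)$. Then $H(X_1^n\mid\mathcal F_0)=n\kappa(\nu)$. The past determines the ergodic component, so $\kappa$, like $h$ and $\chi$, is the average of its values on the ergodic components.

Say that a sequence of random words $W$, with lengths $n\to\infty$, *generates* $\nu$ if the expected frequency in $W$ of each finite word tends to its $\nu$-measure. Every sequence has a subsequence that generates some invariant measure. The following is a variant of the usual upper semicontinuity of entropy.

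**Lemma 4.1.** *Suppose that the words $W$ generate $\nu$. Let $Y$ be a real function of $W$ with $|Y-\varphi_W(0)|=O(|r_W|)$. Then*
$$\limsup\tfrac1nH(W)\le h(\nu),\qquad\limsup\tfrac1nH(W\mid Y)\le\kappa(\nu).$$

*Proof.* Put $Y_j=\varphi_{W_1^j}^{-1}(Y)$, so that
$$|Y_j-\varphi_{W_{j+1}^n}(0)|=O\big(\max_i|r_i|^{n-j}\big).$$
Fix $L$. For $j$ uniform in $[L,n-1]$, the pair $(W_{j-L+1}^{j+1},Y_j)$ converges in law to $(X_{-L+1}^1,Z_0)$.

Let $\mathcal Q$ be a finite partition of $\mathbb R$ into intervals whose endpoints are not atoms of $\pi\nu$. By the chain rule,
$$H(W\mid Y)\le O(L)+\sum_{j=L}^{n-1}H\big(W_{j+1}\mid W_{j-L+1}^j,\mathcal Q(Y_j)\big).$$
Conditional entropy is concave and continuous in the joint law. Hence
$$\limsup\tfrac1nH(W\mid Y)\le H\big(X_1\mid X_{-L+1}^0,\mathcal Q(Z_0)\big).$$
As $L\to\infty$ and $\mathcal Q$ is refined, the right side tends to $\kappa(\nu)$. Omitting $Y$ from the argument gives the bound on $H(W)$. ∎

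We deduce a form of the Feng–Hu dimension formula [7].

**Lemma 4.2.** *If $\nu$ is ergodic, then $\kappa=h-\alpha\chi$.*

*Proof.* Apply Lemma 4.1 with $W=X_1^n$ and $Y=\lambda_n[A_n]_0$. By (5), $H(Y)\le\alpha\chi n+o(n)$, so $\kappa\ge h-\alpha\chi$. Conversely, (5) gives
$$n\kappa\le H(X_1^n\mid[A_n]_0)+H([A_n]_0\mid Z_0)=(h-\alpha\chi)n+o(n).\qquad∎$$

### 4.2 Local entropy

For the rest of this section, $\nu$ is ergodic and $\mu=\pi\nu$. Let $\mu^i$ be the random measure obtained by conditioning $\mu$ on the level-$i$ dyadic interval containing $Z_0$ and rescaling to $[0,1)$. Put $\eta_{i,l}=H_l(\mu^i)/l$.

**Lemma 4.3.** $\displaystyle\lim_{l\to\infty}\limsup_{N\to\infty}\frac1N\sum_{i=0}^N\mathbb E|\eta_{i,l}-\alpha|=0$.

*Proof.* Let $\zeta_j$ be the law of $Z_j$ given $\mathcal X_j$. Put $r_*=\min|r_i|$, and define the stationary sequence
$$V_j=-\tfrac1l\log\zeta_j\big(B(Z_j,2^{-l}/r_*)\big)\ge0.$$
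We first claim that
$$\mathbb E(\alpha-V_0)^+\to0\qquad\text{as }l\to\infty.\tag{9}$$

Let $J$ be the level-$l$ dyadic interval containing $Z_0$. The first $O(l)$ letters determine $J$ up to $O(1)$ possibilities. By (3), the variable $\log(\zeta_0(J)/\mu(J))$ has mean $I(J;\mathcal X_0)=o(l)$. Its negative part has bounded mean, because $\mathbb E(\mu(J)/\zeta_0(J))\le1$. It is therefore $o(l)$ in probability. Summing over the possible intervals $J$ also gives
$$\mathbb E\,\frac{\zeta_0(B(Z_0,2^{-l}/r_*))}{\zeta_0(J)}=O(1).$$
Finally, $\mu(J)\le2^{-\alpha l+o(l)}$ almost surely, by exact dimensionality. These three facts prove (9).

Let $t=t(i)$ be the first $j\ge0$ with $|\lambda_j|\le2^{-i}$. Given $\mathcal X_t$, the law of $Z_0$ is $g_t\zeta_t$, and $r_*2^{-i}\le|\lambda_t|\le2^{-i}$. So the conditional information of $[Z_0]_{i+l}$ given $\mathcal X_t$ is at least $lV_t$. The conditional information $\iota$ of $[Z_0]_i$ given $\mathcal X_t$ has mean $O(1)$. Conditioning decreases entropy, so
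$$l\,\eta_{i,l}\ge\mathbb E\big(lV_{t(i)}-\iota\mid[Z_0]_i\big).$$
It follows that $\mathbb E(\alpha-\eta_{i,l})^+\le\mathbb E(\alpha-V_{t(i)})^++O(1/l)$.

We have $t(i)=O(i)$, and each integer equals $t(i)$ for only $O(1)$ values of $i$. Summing and using stationarity,
$$\frac1N\sum_{i=0}^N\mathbb E(\alpha-\eta_{i,l})^+=O\big(\mathbb E(\alpha-V_0)^++1/l\big).$$
On the other hand, $\mathbb E\eta_{i,l}=(H_{i+l}(\mu)-H_i(\mu))/l$, and the average of this over $i\le N$ tends to $\alpha$. Together with (9), this proves the lemma. ∎

### 4.3 Exponentially small scales

We use the following immediate consequence of Hochman's inverse theorem [10, Theorem 2.7].

**Theorem 4.4** (Hochman). *For every $\varepsilon>0$ and $l\in\mathbb N$ there is $\delta>0$ such that the following holds for all large $L$. Let $\zeta,\theta$ be probability measures on $[0,1)$ with $H_L(\zeta*\theta)<H_L(\zeta)+\delta L$. Then all but at most $\varepsilon L$ of the integers $1\le j\le L$ satisfy*
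$$H_{j+l}(\zeta)-H_j(\zeta)>(1-\varepsilon)l\qquad\text{or}\qquad H_{j+l}(\theta)-H_j(\theta)<\varepsilon l.$$

The next proposition is the analogue of [10, Theorem 1.4] for ergodic measures. The additional difficulty is that $A_n$ and $Z_n$ are dependent.

**Proposition 4.5.** *If $\alpha<1$, then $H([A_n]_{Cn}\mid Z_0)=o(n)$ for every $C\in\mathbb N$.*

*Proof.* Fix $0<\varepsilon<(1-\alpha)/2$. Choose $l$ so that the limit superior in Lemma 4.3 is less than $\varepsilon^2$. Take $\delta$ from Theorem 4.4, and fix a large $L$.

Write $A=A_n$ and $B=Z_n$, and let $N$ be $Cn$ rounded up to a multiple of $L$. Sums over $i$ will run through $0,L,\dots,N-L$. Since $[A+B]_j-[A]_j-[B]_j\in\{0,1\}$, equation (4) and the chain rule give
$$\alpha N+o(n)=H([A+B]_N\mid[A+B]_0)\ge\sum_i\Big(H\big([A]_{i+L}+[B]_{i+L}\mid[A]_i,[B]_i\big)-2\Big).\tag{10}$$

Compare two random laws for the pair $([A]_{i+L},[B]_{i+L})$. The first is its conditional law given $([A]_i,[B]_i)$. The second is the product of the law of $[A]_{i+L}$ given $[A]_i$ and the law of $[B]_{i+L}$ given $[B]_i$. The expected relative entropy of the first with respect to the second is
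$$I([A]_{i+L};[B]_{i+L})-I([A]_i;[B]_i).$$
These quantities sum to at most $I(A;B)$, which is $o(n)$ by (3). Both laws live on the same set of $4^L$ points. By Pinsker's inequality and uniform continuity of entropy, replacing the first law by the second changes the sum in (10) by $o(n)$.

Let $\theta^i$ be the law of $A$ given $[A]_i$, and $\mu^i$ the law of $B$ given $[B]_i$, both rescaled to $[0,1)$. Since $B$ has law $\mu$, we have $\sum_i\mathbb EH_L(\mu^i)=\alpha N+o(n)$. So (10) becomes
$$\sum_i\mathbb E\big(H_L(\mu^i*\theta^i)-H_L(\mu^i)\big)\le O(N/L)+o(n).$$
Each integrand is at least $-O(1)$. Thus the expected proportion of indices $i$ for which it is at least $\delta L$ is $O(1/(\delta L))+o(1)$. For these indices we use the bound $H_L(\theta^i)\le L$.

For the other indices Theorem 4.4 applies. Every probability measure $\theta$ on $[0,1)$ satisfies $H_L(\theta)\le l+\frac1l\sum_{j=1}^L(H_{j+l}(\theta)-H_j(\theta))$. Hence
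$$H_L(\theta^i)\le l+2\varepsilon L+\#\big\{1\le j\le L:\ H_{j+l}(\mu^i)-H_j(\mu^i)>(1-\varepsilon)l\big\}.$$
With $\eta$ computed at the point $B$, we have
$$\tfrac1l\big(H_{j+l}(\mu^i)-H_j(\mu^i)\big)=\mathbb E(\eta_{i+j,l}\mid[B]_i).$$
Since $1-\varepsilon>\alpha+\varepsilon$, this exceeds $1-\varepsilon$ with probability at most $\varepsilon^{-1}\mathbb E|\eta_{i+j,l}-\alpha|$. By the choice of $l$,
$$H([A]_N\mid[A]_0)=\sum_i\mathbb EH_L(\theta^i)\le\Big(3\varepsilon+\frac lL+O\Big(\frac1{\delta L}\Big)\Big)N+o(n).$$
Let $n\to\infty$, then $L\to\infty$, then $\varepsilon\to0$. We obtain $H([A_n]_{Cn}\mid[A_n]_0)=o(n)$, and (5) completes the proof. ∎

## 5 The dimension of ergodic measures

### 5.1 The condition on the ratios

Fix signed non-constant monomials $R_1,\dots,R_m$. Consider the square minors of all matrices whose rows have the form $P_w-P_{w'}$, with $|w|=|w'|\le n$. Let $\mathcal P(n,L)$ be the set of those minors that are nonzero and have order at most $L$. It consists of $2^{O(n)}$ integer polynomials.

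**Definition 5.1.** A vector $\rho\in(0,1)^k$ has *Property (D)* if its coordinates are algebraically independent and, for every list $R_1,\dots,R_m$ and every $L$, there is $C$ such that for infinitely many $n$,
$$|\Delta(\rho)|>2^{-Cn}\qquad\text{for all }\Delta\in\mathcal P(n,L).$$

Let $E_k$ be the set of vectors that do not have Property (D). We estimate it by higher-order transversality, as in [10].

**Proposition 5.2.** $\dim_HE_k\le k-1$.

*Proof.* The algebraically dependent vectors lie on countably many algebraic hypersurfaces. It therefore suffices to fix the monomials, the integer $L$, and a cube $Q=[0,b]^k$ with $b<1$, and to estimate the set $E\subseteq Q$ on which the displayed condition fails for every $C$.

The family $\bigcup_n\mathcal P(n,L)$ is locally uniformly bounded on $\mathbb D^k$. Each member has a nonzero integer coefficient of degree at most $L$, so zero is not in its closure. Hence there are $J\in\mathbb N$ and $c>0$ such that
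$$\max_{|\beta|\le J}|\partial^\beta\Delta(x)|\ge c$$
for every member $\Delta$ and every $x\in Q$. Otherwise, Montel's theorem would give a nonzero limit vanishing to infinite order at a point of $Q$. The derivatives of order at most $J+1$ are uniformly bounded on $Q$.

Fix $0<\gamma<1$ and a large $C$, and put $\epsilon_j=2^{-Cn\gamma^j}$. Let $n$ be large enough that $\epsilon_J<c$. Suppose that $|\Delta(x)|\le\epsilon_0$. Let $j+1\le J$ be the least order at which some derivative at $x$ exceeds $\epsilon_{j+1}$ in modulus. Then some derivative $f$ of order $j$ and some coordinate $i$ satisfy
$$|f(x)|\le\epsilon,\qquad|\partial_if(x)|>\epsilon^\gamma,\qquad\text{where }\epsilon=\epsilon_j.\tag{11}$$

Cut $Q$ into $O(\epsilon^{-(k-1)})$ columns of width at most $\epsilon$, parallel to the $i$th axis. Cut each column into $O(\epsilon^{-\gamma})$ boxes on which $\partial_if$ varies by at most $\epsilon^\gamma/2$. Within one box, the $i$th coordinates of the solutions of (11) differ by $O(\epsilon^{1-\gamma})$. So the solutions of (11) can be covered by $O(\epsilon^{-(k-1)-2\gamma})$ cubes of side $\epsilon$.

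Do this for all $\Delta\in\mathcal P(n,L)$ and all choices of $f$ and $i$. The $(k-1+3\gamma)$th powers of the side lengths sum to at most $2^{O(n)}2^{-Cn\gamma^J}$. This is summable in $n$ when $C$ is large. Every point of $E$ is covered for all large $n$, so $\dim_HE\le k-1+3\gamma$. Let $\gamma\to0$. ∎

### 5.2 Finite relations with prescribed beginnings

Let $\nu$ be ergodic with $\alpha<1$, and let $\Sigma$ and $U$ be as in Section 3.2. Put $d=\dim U$. By Theorem 3.2, the annihilator of $U$ has a basis $\ell_1,\dots,\ell_{m-d}\in\mathbb Z[z]^m$. For a finite word $w$, put
$$\Gamma(w)=\big(R_w,\ \ell_1\cdot P_w,\ \dots,\ \ell_{m-d}\cdot P_w\big).$$

**Lemma 5.3.** $H(\Gamma(X_1^n)\mid\mathcal F_0)=O(\log n)$.

*Proof.* Let $b$ bound the degrees of the $\ell_i$, and put $R=R_{X_1^n}$. We have
$$\ell_i\cdot P_{X_1^n}=\ell_i\cdot P_{X_1^\infty}-R\;\ell_i\cdot P_{X_{n+1}^\infty}.$$
The left side has degree less than $\deg R+b$. The first term on the right is $\mathcal F_0$-measurable, by Theorem 3.2. In degrees less than $\deg R+b$, the second term is determined by $R$ and $X_{n+1}^{n+b}$. This pair takes at most $(n+1)^mm^b$ values. ∎

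**Lemma 5.4.** *Let $(x,y)\in\Sigma$ and $l,C\in\mathbb N$. For all large $n$ there are words $w,w'$, of equal length at most $n$ and beginning with $x_1^l$ and $y_1^l$ respectively, such that*
$$P_w-P_{w'}\in U,\qquad|a\cdot(P_w-P_{w'})(\rho)|\le2^{-Cn}.$$

*Proof.* For $v\in\Lambda^n$ put
$$J(v)=\big(\Gamma(v),\,[\varphi_v(0)/r_v]_{Cn}\big),$$
and let $J_n=J(X_1^n)$. By Lemma 5.3 and Proposition 4.5, $H(J_n\mid\mathcal F_0)=o(n)$. Hence
$$\sum_{j=0}^{n-l}I(X_{j+1}^{j+l};J_n\mid\mathcal F_j)=\sum_{j=0}^{n-l}\big(H(J_n\mid\mathcal F_j)-H(J_n\mid\mathcal F_{j+l})\big)\le l\,H(J_n\mid\mathcal F_0)=o(n).\tag{12}$$

It suffices to find a word $u$, and words $w,w'$ with the prescribed beginnings, such that $uw,uw'\in\Lambda^n$ and $J(uw)=J(uw')$. Indeed, $P_{uw}-P_{uw'}=R_u(P_w-P_{w'})$, so equality of the first components gives $P_w-P_{w'}\in U$ and $r_w=r_{w'}$. Equality of the second components then gives $|\varphi_w(0)-\varphi_{w'}(0)|\le|r_w|2^{-Cn}$.

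Suppose that no such words exist. Because $(x,y)\in\Sigma$, there is $c>0$ such that, with probability at least $c$, both $x_1^l$ and $y_1^l$ have conditional probability at least $c$ of being $X_{j+1}^{j+l}$, given $\mathcal F_j$. By stationarity, $c$ does not depend on $j$.

Given $\mathcal F_j$, the word $u=X_1^j$ is known. By our supposition, each value of $J_n$ then excludes one of the two beginnings. On the event just described, the conditional law of $(X_{j+1}^{j+l},J_n)$ is therefore at total variation distance at least $c$ from the product of its marginals. By Pinsker's inequality, every term on the left of (12) is at least $2c^3$. This is impossible for large $n$. ∎

### 5.3 Proof of Theorem 1.1

Let $\rho$ have Property (D). By Section 2, it is enough to show that $h_\Phi\le\alpha\chi$ when $\alpha<1$. We keep the notation of Section 5.2. Algebraic independence ensures that every nonzero element of $\mathbb Q(z)$ is defined and nonzero at $\rho$.

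We claim that
$$a\in\operatorname{span}_{\mathbb R}\{\ell_1(\rho),\dots,\ell_{m-d}(\rho)\}.\tag{13}$$
The vectors $\ell_i(\rho)$ are linearly independent, so this is clear if $d=0$.

Suppose that $d\ge1$. Choose pairs $(x^s,y^s)\in\Sigma$, for $1\le s\le d$, whose differences $P_{x^s}-P_{y^s}$ form a basis of $U$. Choose a set $S$ of $d$ coordinates on which their minor is nonzero, and let $L$ be the order of this minor. Let $(v^i)_{i\in S}$ be the basis of $U$ with $v^i_j=\delta_{ij}$ for $j\in S$. By Theorem 3.2, $v^i\in\mathbb Q(z)^m$.

Fix $C$, and apply Lemma 5.4 to each pair, with $l=L+1$. For all large $n$ we obtain vectors $F^s=P_{w^s}-P_{w'^s}\in U$ that agree with $P_{x^s}-P_{y^s}$ in all degrees up to $L$. Consequently
$$\Delta_n:=\det(F^s_i)_{1\le s\le d,\ i\in S}\in\mathcal P(n,L).$$
Since $F^s=\sum_{i\in S}F^s_iv^i$, the same lemma gives
$$\Big|\sum_{i\in S}F^s_i(\rho)\,\big(a\cdot v^i(\rho)\big)\Big|\le2^{-Cn}\qquad(1\le s\le d).$$
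The numbers $F^s_i(\rho)$ are bounded independently of $n$. By Cramer's rule,
$$|\Delta_n(\rho)|\cdot\max_{i\in S}|a\cdot v^i(\rho)|=O(2^{-Cn}).$$

Here $C$ is arbitrary and $L$ does not depend on it. Property (D) therefore forces $a\cdot v^i(\rho)=0$ for every $i\in S$. The annihilator of the $d$ independent vectors $v^i(\rho)$ is spanned by the $\ell_i(\rho)$, so (13) follows.

By (13), the map $\varphi_w$ is a function of $\Gamma(w)$. Lemma 5.3 now gives $H(g_n\mid\mathcal F_0)=O(\log n)$, and hence
$$n\kappa=H(X_1^n\mid\mathcal F_0)\le H(X_1^n\mid g_n)+O(\log n)=(h-h_\Phi)n+o(n).$$
By Lemma 4.2, $h_\Phi\le\alpha\chi$. ∎

## 6 $L^q$ spectra, Assouad spectra and slices

Throughout this section $\rho\notin E_k$. Theorem 1.1 and Lemma 4.2 give
$$\kappa=h-\min\{\chi,h_\Phi\}\qquad\text{for every ergodic measure.}\tag{14}$$

Let $\mathcal W_\delta$ be the set of words $w$ with $|r_w|\le\delta$ that have no proper prefix with this property. For these words, $|r_w|$ is comparable to $\delta$ and $|w|$ is comparable to $\log(1/\delta)$.

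### 6.1 Proof of Theorem 1.2

Let $Q_n(T)$ be the sum in (2). Because $q>1$, it is supermultiplicative in $n$. So the limit in (2) exists and equals $\sup_n\frac1n\log Q_n(T)$. As a function of $T$, its difference quotients lie between two positive constants, and thus it has a unique zero $T=T(q)$. For this value, $Q_n(T)\le1$ for all $n$.

Write $S_\delta=\sum_J\mu(J)^q$, where $J$ ranges over the intervals $[j\delta,(j+1)\delta)$.

*Lower bounds for $S_\delta$.* Hölder's inequality gives $S_\delta\ge c\,\delta^{q-1}$.

Now let $T'>T$. For some $n$ we have $Q_n(T')>(n+1)^m$, so a single ratio $\lambda$ satisfies $\sum_{r_g=\lambda}p_n(g)^q>|\lambda|^{T'}$. Take $\delta=|\lambda|^j$. Each measure $g\mu$ with $r_g=\lambda^j$ gives mass bounded below to some interval $J$. Therefore
$$S_\delta\ge c\sum_{r_g=\lambda^j}p_{nj}(g)^q\ge c\,\delta^{T'}.$$
Changing $\delta$ by a bounded factor changes $S_\delta$ by a bounded factor. It follows that $S_\delta\ge\delta^{\min\{q-1,T\}+o(1)}$.

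*Upper bound for $S_\delta$.* Write $p_w=\prod_jp_{w_j}$. For a length $n$, put
$$M(J)=\sum\{p_w:w\in\mathcal W_\delta\cap\Lambda^n,\ \varphi_w(0)\in J\},\qquad S=\sum_JM(J)^q.$$
We have $\mu=\sum_{w\in\mathcal W_\delta}p_w\,\varphi_w\mu$, and only $O(\log(1/\delta))$ lengths occur. So we can choose $n$ with $S_\delta\le\delta^{-o(1)}S$.

Choose $J$ with probability $M(J)^q/S$. Then choose one of its words, $W=w$, with probability $p_w/M(J)$. Let $Y$ be the left endpoint of $J$. Direct calculation gives
$$\log S=H(W)+(q-1)H(W\mid Y)+q\,\mathbb E\log p_W.$$

Given any sequence $\delta\to0$, pass to a subsequence along which the words $W$ generate a measure $\nu$. Then $\frac1n\log(1/\delta)\to\chi(\nu)$. Put $b(\nu)=-\mathbb E\log p_{X_1}$. Lemma 4.1 gives
$$\limsup\tfrac1n\log S\le h+(q-1)\kappa-qb.$$
It remains to show that the right side is at most $-\min\{q-1,T\}\chi$. All the quantities involved are averages over ergodic components, so we may assume that $\nu$ is ergodic. By (14), the required inequality is
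$$(q-1)\min\{\chi,h_\Phi\}+q(b-h)\ge\min\{q-1,T\}\,\chi.\tag{15}$$

If $\chi\le h_\Phi$, this follows from $b\ge h$. Otherwise, let $\nu_n$ be the law of $g_n$. By Jensen's inequality,
$$0\ge\log Q_n(T)\ge\mathbb E\log\frac{p_n(g_n)^q|\lambda_n|^{-T}}{\nu_n(g_n)}=Tn\chi-(q-1)H(g_n)-qD(\nu_n\|p_n).$$
Relative entropy does not increase under the map $w\mapsto\varphi_w$, so $D(\nu_n\|p_n)\le nb-H(X_1^n)$. Dividing by $n$ and passing to the limit gives $T\chi\le(q-1)h_\Phi+q(b-h)$. This proves (15). ∎

### 6.2 Proof of Theorem 1.3

Let $N(E,r)$ be the least number of intervals of length $r$ that cover $E$. The quasi-Assouad dimension of $K$ is the infimum of the numbers $s$ such that, for every $0<\vartheta<1$,
$$\sup_xN(K\cap B(x,\delta),r)=O_\vartheta\big((\delta/r)^s\big)\qquad\text{for }0<r\le\delta^{1/\vartheta}<1.$$
The Assouad spectrum at $\vartheta$ is defined using only $r=\delta^{1/\vartheta}$. It lies between $\overline{\dim}_BK$ and $\dim_{qA}K$ [8]. By Falconer [4], the box dimension of $K$ exists and equals $s:=\dim_HK$. We may assume that $s<1$.

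Let $N_\delta$ be the maximum, over $x$, of the number of distinct maps $\varphi_w$ with $w\in\mathcal W_\delta$ and $\varphi_wK\cap B(x,\delta)\ne\emptyset$. The asymptotically weak separation condition is the statement
$$N_\delta=\delta^{-o(1)}.\tag{16}$$

Suppose that (16) fails. Then, along a sequence $\delta\to0$, there are a point $x$ and a length $n$ such that at least $2^{cn}$ of these maps come from words of length $n$. Here $c>0$ is fixed.

Call a word *reduced* if it is lexicographically least among the words of its length that define the same map. Subwords of reduced words are reduced. Let $W$ be uniform on the reduced words of length $n$ that represent our maps, and let $Y=x$. By Lemma 4.1, a subsequence generates a measure with $\kappa>0$ under which almost every sequence has only reduced subwords.

Some ergodic component $\nu$ has both of these properties. Distinct reduced words of equal length define distinct maps, so $h_\Phi(\nu)=h(\nu)$. Since $\dim\pi\nu\le s<1$, Theorem 1.1 gives $h_\Phi(\nu)<\chi(\nu)$. Then (14) gives $\kappa(\nu)=0$, a contradiction. This proves (16).

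For every $\varepsilon>0$ we now have
$$N(K\cap B(x,\delta),r)\le N_\delta\,N(K,r/\delta)=O_\varepsilon\big(N_\delta\,(\delta/r)^{s+\varepsilon}\big).$$
If $r\le\delta^{1/\vartheta}$, then $\delta/r\ge\delta^{1-1/\vartheta}$, and (16) gives $N_\delta=O_{\varepsilon,\vartheta}((\delta/r)^\varepsilon)$. Hence $\dim_{qA}K\le s$. ∎

### 6.3 Proof of Corollary 1.4

Let $\psi_i$ be the given homotheties. Exclude the countably many directions of the nonzero vectors $\psi_w(0)-\psi_{w'}(0)$. Projecting along any other direction gives a system on the line with the same ratios and no exact overlaps.

Take $p_i=|r_i|^s$, so that $T(q)=s(q-1)$. Theorem 1.2, applied with $q$ arbitrarily large, shows that every interval of length $O(\delta)$ has $\mu$-measure at most $\delta^{\min\{1,s\}-o(1)}$.

Let $\ell$ be a line in the direction of projection. Every $w\in\mathcal W_\delta$ for which $\psi_wF$ meets $\ell$ contributes mass at least $c\,\delta^s$ to one fixed interval of length $O(\delta)$. There are therefore at most $\delta^{-\max\{0,s-1\}-o(1)}$ such words. The corresponding sets $\psi_wF$ have diameter $O(\delta)$ and cover $F\cap\ell$. ∎
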